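\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\St}{\mathbb{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Cart}{Cart}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator*{\colim}{colim}

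\title{Tate blueshift and splitting for $K(n)$-local spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compare $K(n)$-local spheres of different heights. First, for every prime and every $m\geq 1$, we construct a map of $E_\infty$-rings from the $K(m^2+m)$-local sphere to the $K(m)$-local sphere. Second, whenever $n>m$ and $n\equiv m \bmod m^2$, we show that the $K(m)$-local sphere splits off the $K(m)$-localizations of both the $K(n)$-local sphere and its Tate construction. This proves the $K(m)$-local form of Hopkins' weak chromatic splitting conjecture for infinitely many $n$, at every prime and every height $m$. Both results come from a blueshift theorem for the fixed points of Lubin--Tate theory under an arbitrary closed subgroup of the height $m$ stabilizer group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

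\subsection{History, motivation, and main results}

Fix a prime $p$. The $p$-complete sphere is assembled from the local spheres $L_{K(n)}S$, and the basic question of transchromatic homotopy theory is how much $L_{K(n)}S$ remembers about a lower height $m\geq 1$. The question concerns the two maps
\begin{equation}\label{eq:main}
L_{K(m)}S\longrightarrow L_{K(m)}L_{K(n)}S\longrightarrow L_{K(m)}\big((L_{K(n)}S)^{tC_p}\big),
\end{equation}
where $(-)^{tC_p}$ is the Tate construction for the trivial action. The first map is the subject of chromatic splitting, and the composite is the subject of Tate blueshift. Here is some of their history.

\begin{enumerate}
\item[\textbf{1995:}] Hovey \cite{Hov95} recorded Hopkins' chromatic splitting conjecture. Its weak form asserts that $L_{n-1}S^\wedge_p\to L_{n-1}L_{K(n)}S$ has a retraction. This would split the first map in \eqref{eq:main}, or equivalently give a unit-preserving map $L_{K(n)}S\to L_{K(m)}S$. For $n=2$ the weak form was eventually confirmed by extensive calculations \cite{SY95,GHM14,BGH22}.
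\item[\textbf{1996:}] Hovey--Sadofsky \cite{HS96} showed that the Tate construction lowers chromatic Bousfield classes.
\item[\textbf{1998:}] Ando--Morava--Sadofsky \cite{AMS98} decomposed $E(n)^{tC_p}$, $K(n-1)$-locally, into copies of $E(n-1)$. They also recorded a conjecture of Hopkins and Mahowald describing the corresponding Tate construction for finite spectra.
\item[\textbf{2019:}] Li--Lorman--Quigley \cite{LLQ19} proved such a decomposition for the $C_2$-fixed points $ER(n)$. They asked what happens for the fixed points of Lubin--Tate theory under larger subgroups of the stabilizer group.
\item[\textbf{2024:}] Barthel--Schlank--Stapleton--Weinstein \cite{BSSW24} computed the rationalization of $L_{K(n)}S$.
\item[\textbf{2026:}] Barthel--Mann--Ray--Schlank--Senger--Weinstein--Zhou \cite{BMR26} studied chromatic splitting for $n=m+1$. For the same pair of heights, Huang \cite{Hua26} identified $(L_{K(n)}Y)^{t\Sigma_p}$ with $L_{n-1}L_{K(n)}Y$ when $Y$ is finite of type $n-1$. The preprint \cite{OAI26} shows that at $n=p=3$ the spectrum $L_{n-1}L_{K(n)}S$ is not finitely built from lower local spheres.
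\end{enumerate}

Primes that are small relative to the height are a real difficulty. For example, the first map in \eqref{eq:main} does not split when $(m,n)=(p-1,p)$ and $p\geq 5$; see Remark~\ref{rem:obstruction}. To my knowledge, there was no pair $n>m\geq 2$ for which it was known to split at all primes. The following theorems hold at every prime and every height $m\geq 1$.

\begin{thmx}[Ring maps between local spheres, Theorem~\ref{thm:ringmap}]\label{A}
There is a map of $E_\infty$-rings
\[L_{K(m^2+m)}S\longrightarrow L_{K(m)}S.\]
\end{thmx}

In particular, there is a tower of $E_\infty$-rings
\[\cdots\longrightarrow L_{K(42)}S\longrightarrow L_{K(6)}S\longrightarrow L_{K(2)}S\longrightarrow L_{K(1)}S.\]

\begin{thmx}[Chromatic and Tate splitting, Theorem~\ref{thm:split}]\label{B}
Let $n>m$ and $n\equiv m\bmod m^2$. Let $\Sigma$ be a finite group of order divisible by $p$, acting trivially. For every finite spectrum $X$, the maps
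\[L_{K(m)}X\longrightarrow L_{K(m)}L_{K(n)}X,\qquad
L_{K(m)}X\longrightarrow L_{K(m)}\big((L_{K(n)}X)^{t\Sigma}\big)\]
have retractions, natural in $X$.
\end{thmx}

Both theorems come from the case $H=\St_m$ of a result addressing the question of Li, Lorman, and Quigley. Let $\Gamma_m$ be the Honda formal group of height $m$ over $k=\F_{p^m}$. Write $D$ for its division algebra of quasi-endomorphisms, $\St_m=\cO_D^\times$ for its automorphism group, and $E_m=E(k,\Gamma_m)$ for its Lubin--Tate theory.

\begin{thmx}[Blueshift for Lubin--Tate fixed points, Theorem~\ref{thm:blueshift}]\label{C}
Let $H\subseteq\St_m$ be a closed subgroup, and let $d$ be the dimension of its $\Q_p$-span in $D$. Let $n>m$ and $n\equiv m\bmod d$. Then $H$ acts faithfully on a formal group of height $n$ over $k$ whose Lubin--Tate theory $E_n$ has the following properties.
\begin{enumerate}
\item If $\Omega$ is an algebraic closure of $k((u))$, there is a map of $E_\infty$-rings
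\[E_n^{hH}\longrightarrow E(\Omega,\Gamma_m)^{hH}.\]
When $H$ is pro-$p$, it extends to a map of $E_\infty$-rings out of $(E_n^{hH})^{tC_p}$.
\item For any $H$, and any $\Sigma$ as in Theorem~\ref{B}, there is a unit-preserving map of spectra
\[(E_n^{hH})^{t\Sigma}\longrightarrow E_m^{hH}.\]
\end{enumerate}
\end{thmx}

We record three consequences.

\begin{rem}
A map of finite spectra that is essential $K(m)$-locally is essential $K(n)$-locally for every $n>m$ with $n\equiv m\bmod m^2$. Hence a map that is $K(n)$-locally null for all sufficiently large $n$ is $K(m)$-locally null for every $m\geq 1$.
\end{rem}

\begin{rem}
Every element of $\pi_*S$ detected by $E_m^{hH}$ is detected by $E_n^{hH}$, and even by its Tate construction. At $p=2$, for instance, every element detected by $E_2^{hG_{24}}$ is detected by $E_n^{hG_{24}}$ for all $n\equiv 2\bmod 4$. For $H=C_{2^j}$ we have $d=2^{j-1}$, which is the drop in height anticipated in \cite{LLQ19}.
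\end{rem}

\begin{rem}
For $m=1$ the congruence in Theorem~\ref{B} is vacuous. The case $n=p=2$ recovers the splitting of $L_{K(1)}S\to L_{K(1)}L_{K(2)}S$ due to Beaudry--Goerss--Henn \cite{BGH22}, with no calculation of group cohomology. Theorem~\ref{A} makes this splitting multiplicative.
\end{rem}

\subsection{Overview of the main ideas}

\subsubsection{Formal groups that keep their endomorphisms}
A point of height $m$ in the height $n$ Lubin--Tate space leads to a map from $E_n$ to a Lubin--Tate theory of height $m$. To reach the $K(m)$-local sphere, we need a point whose stabilizer is all of $\St_m$. Such points exist. The ring $\cO_D$ is generated by $W(k)$ and an element $\Pi$ with $\Pi^m=p$. We construct a formal group $\G$ over $k[[u]]$ on which $\cO_D$ acts, with
\[\Pi(x)=ux^p+_{\G}x^{p^{m+1}}.\]
Its generic fiber has height $m$ and its special fiber has height $m(m+1)$. This formal group, and its use to compare local spheres, is the main new ingredient.

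\subsubsection{Sketch of proof of Theorems~\ref{B} and~\ref{C}}
We must realize the resulting point by a map of spectra that is coherently and continuously equivariant. We do so by inverting Euler classes in the $E_n$-cohomology of the groups $(\Z/p^r)^{n-m}$, letting $r\to\infty$, and localizing at $K(m)$. The outcome is the Lubin--Tate theory of a perfect ring, so maps out of it are determined by algebra. It also receives a map from $E_n^{tC_p}$, which gives the statements about the Tate construction.

The ring obtained in this way is a form of Stapleton's transchromatic character ring \cite{Sta13}. Its perfectness is a local analog of the perfectness of Igusa varieties \cite{CS17}. Nonequivariant maps from $E_n$ to Lubin--Tate theories of lower height also follow from the chromatic Nullstellensatz \cite{BSY22}. The comparison of adjacent heights through degenerating formal groups was developed by Torii \cite{Tor03}.

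\subsubsection{Sketch of proof of Theorem~\ref{A}}
For $H=\St_m$, the target in Theorem~\ref{C}(1) is the $K(m)$-local sphere with its residue field extended to $\Omega$. When $n=m^2+m$, the fixed locus of $\St_m$ is a curve with an automorphism of infinite order. We enlarge $\Omega$ until the homotopy fixed points of this automorphism are just $L_{K(m)}S$.

\subsection{Future work}

\subsubsection{Gluing the retractions}
Our retractions are $K(m)$-local. We do not construct unit-preserving maps $L_{K(n)}S\to L_mS^\wedge_p$. If such a map existed for each $m$ and some $n$, then chromatic convergence would show that the functors $L_{K(n)}$ jointly detect all maps of finite $p$-local spectra.

\subsubsection{Other heights}
The congruences above are exactly the conditions under which our geometric input exists (Lemma~\ref{lem:necessary}). We do not know whether Theorem~\ref{B} holds for all sufficiently large $n$.

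\subsubsection{Wedge decompositions}
For a proper subgroup $H$, Theorem~\ref{C} gives a map but not a wedge decomposition like that of \cite{LLQ19}. It is natural to ask whether the map in part (2) has a $K(m)$-local section when $H$ is finite.

\subsection{Organization}
Section~\ref{sec:LT} collects facts about Lubin--Tate theories and their fixed points. Section~\ref{sec:deg} constructs the formal groups. Section~\ref{sec:tate} turns each of them into a map of $E_\infty$-rings. Section~\ref{sec:main} proves Theorems~\ref{C}, \ref{B}, and~\ref{A}, in that order.

\subsection{Notation}
Formal groups are commutative and one-dimensional, and admit a coordinate. A morphism of pairs $(A,\Gamma)\to(A',\Gamma')$ is a ring map together with an isomorphism $\Gamma_{A'}\cong\Gamma'$. The ideal $I_m=(p,u_1,\dots,u_{m-1})$ defines the locus of height at least $m$. The formal group of a complex periodic ring spectrum $T$ is $\G_T$. We write $C(Z,Q)$ for continuous maps $Z\to Q$, and $\varphi$ for the Witt vector Frobenius. The letter $H$ always denotes a compact $p$-adic Lie group.

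\section{Lubin--Tate theories and their fixed points}\label{sec:LT}

We recall the universal property of Lubin--Tate theory and fix a model for continuous homotopy fixed points. We then show that this model is insensitive to a valuation topology on the residue field.

\subsection{Lubin--Tate theories of perfect rings}
We use Lurie's form of the Goerss--Hopkins--Miller theorem.

\begin{thm}[{\cite[\S\S5.1, 5.2, 5.4]{Lur18}}]\label{thm:lurie}
Let $A$ be a perfect $\F_p$-algebra.
\begin{enumerate}
\item Let $\Gamma$ be a formal group of exact height $m$ over $A$. There is an even periodic $K(m)$-local $E_\infty$-ring $E(A,\Gamma)$ with $\pi_0\cong W(A)[[u_1,\dots,u_{m-1}]]$ whose reduction modulo $I_m$ is $(A,\Gamma)$. For every complex periodic $K(m)$-local $E_\infty$-ring $T$, the space of $E_\infty$-maps $E(A,\Gamma)\to T$ is the set of morphisms $(A,\Gamma)\to(\pi_0T/I_m,\G_T)$.
\item There is a connective $p$-complete $E_\infty$-ring $S_{W(A)}$ whose mod $p$ homology is $A$, concentrated in degree $0$. For $p$-complete $T$, the space of $E_\infty$-maps $S_{W(A)}\to T$ is the set $\Hom(A,\pi_0T/p)$.
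\end{enumerate}
\end{thm}

Maps from a perfect ring lift uniquely along nilpotent extensions of $\F_p$-algebras. Hence $E(A,\Gamma)$ is naturally an $S_{W(A)}$-algebra.

\begin{lem}\label{lem:recognize}
Let $T$ be an even periodic $E_\infty$-ring such that $p,u_1,\dots,u_{m-1}$ is regular on $\pi_0T$. Suppose that $A=\pi_0T/I_m$ is perfect and that $\G_T$ has exact height $m$ over $A$. Then $L_{K(m)}T\simeq E(A,\G_T)$.
\end{lem}

\begin{proof}
Since $u_m$ is invertible modulo $I_m$, the ring $L_{K(m)}T$ is the $I_m$-completion of $T$. It is even periodic, with the same regular sequence and the same quotient $A$. Theorem~\ref{thm:lurie} gives a map $E(A,\G_T)\to L_{K(m)}T$. This is a map of $I_m$-complete modules and an equivalence modulo $I_m$.
\end{proof}

\subsection{Continuous homotopy fixed points}
By a \emph{free $H$-set} we mean a profinite $H$-set $P$ isomorphic to $H\times Z$ for some profinite set $Z$. If $H$ acts continuously on a topological ring or module $Q$, let $Q\ang{P}$ denote the set of continuous equivariant maps $P\to Q$. A trivialization of $P$ identifies it with $C(Z,Q)$.

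Suppose that $H$ acts on a pair $(Q,\Gamma)$, and that the coefficients of the isomorphisms of formal groups depend continuously on $h\in H$. Then $Q\ang{P}$ carries a formal group, functorially in $P$, which we again call $\Gamma$. In a trivialization it is the constant formal group over $C(Z,Q)$, and a change of trivialization $Z\to H$ acts through the given isomorphisms. Identities in $Q\ang{P}$ can be checked one orbit at a time. We use this to verify naturality in $P$.

Now let $\kappa$ be a discrete perfect field, let $\Gamma$ have height $m$ over $\kappa$, and let $H\to\Aut(\Gamma)$ be continuous. Define
\[\cE_\kappa(P)=E(\kappa\ang{P},\Gamma),\qquad E(\kappa,\Gamma)^{hH}=\Tot\,\cE_\kappa(H^{\bullet+1}).\]
The functor $\cE_\kappa$ takes finite disjoint unions to products, and $\pi_0\cE_\kappa(P)=(\pi_0E(\kappa,\Gamma))\ang{P}$. For $E_m$, this is the usual cosimplicial model for the fixed points of Devinatz--Hopkins \cite{DH04}.

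\begin{lem}\label{lem:retract}
\leavevmode
\begin{enumerate}
\item If $\kappa\subseteq\kappa'$ are perfect fields, then $E(\kappa,\Gamma)^{hH}\to E(\kappa',\Gamma)^{hH}$ has a retraction.
\item If $H_1\subseteq H$ is open and normal of index prime to $p$, then $E(\kappa,\Gamma)^{hH}\to E(\kappa,\Gamma)^{hH_1}$ has a retraction.
\item If $\kappa$ is algebraically closed and $H=\Aut(\Gamma)$, then $L_{K(m)}S_{W(\kappa)}\to E(\kappa,\Gamma)^{hH}$ is an equivalence.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By the universal properties in Theorem~\ref{thm:lurie},
\[\cE_{\kappa'}(P)\simeq L_{K(m)}\big(S_{W(\kappa')}\otimes_{S_{W(\kappa)}}\cE_\kappa(P)\big)\]
naturally in $P$. A $\kappa$-basis of $\kappa'$ containing $1$ exhibits $S_{W(\kappa')}$ as a completed free $S_{W(\kappa)}$-module. Project onto the summand indexed by $1$.

(2) There is an $H_1$-equivariant retraction $H\to H_1$. So $H_1^{\bullet+1}\to H^{\bullet+1}$ is an $H_1$-equivariant simplicial homotopy equivalence. Inducing up to $H$ gives
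\[E(\kappa,\Gamma)^{hH_1}\simeq\Tot\,\cE_\kappa(H/H_1\times H^{\bullet+1}).\]
The action of $H/H_1$ on $\cE_\kappa(H/H_1\times P)$ is coinduced, with homotopy fixed points $\cE_\kappa(P)$. Thus $E(\kappa,\Gamma)^{hH}$ is the spectrum of homotopy fixed points of $H/H_1$ on $E(\kappa,\Gamma)^{hH_1}$. The order of this group is invertible, so averaging gives a retraction.

(3) We may assume that $\Gamma$ is defined over $\F_p$. Put $E'=E(\F_p,\Gamma)$. The automorphism scheme of $\Gamma$ over $\kappa$ is $\Spec C(H,\kappa)$. Hence $\cE_\kappa(H^{j+1})$ and $L_{K(m)}(S_{W(\kappa)}\otimes E'^{\otimes (j+1)})$ corepresent the same functor of $T$: the set of $\kappa$-algebra structures on $\pi_0T/I_m$ together with $j+1$ isomorphisms $\Gamma\cong\G_T$. Our cosimplicial ring is therefore the $K(m)$-local $E'$-Adams resolution of $L_{K(m)}S_{W(\kappa)}$. It converges because every $K(m)$-local spectrum is $K(m)$-locally $E'$-nilpotent, by the Hopkins--Ravenel theorem \cite[Ch.~8]{Rav92}; see also \cite[App.~A]{DH04}.
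\end{proof}

\subsection{Valued residue fields}
Let $\Omega$ be an algebraic closure of a local field of characteristic $p$. Let $\Gamma$ have height $m$ over $\Omega$, and let $H\to\Aut(\Gamma)$ be continuous. The ring $\Omega\ang{P}$ consists of the locally constant functions on $P/H$. We will also meet the larger ring
\[\Omega^\tp\ang{P}=\bigcup_{\Omega'}C(P/H,\Omega'),\]
where $\Omega'\subset\Omega$ runs over the finite extensions of the local field, each with its valuation topology. This ring is perfect. We equip it with the formal group obtained by base change from $\Omega\ang{P}$, and put $\cE_\Omega^\tp(P)=E(\Omega^\tp\ang{P},\Gamma)$.

\begin{lem}\label{lem:topology}
The map $E(\Omega,\Gamma)^{hH}\to\Tot\,\cE_\Omega^\tp(H^{\bullet+1})$ is an equivalence.
\end{lem}

\begin{proof}
Both sides are $K(m)$-local, so we may smash with a finite spectrum $Y$ of type $m$. It then suffices to obtain an isomorphism on the $E_2$-pages of the spectral sequences for $\Tot$.

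Put $E=E(\Omega,\Gamma)$. Each $\pi_j(E\otimes Y)$ has finite length over $\pi_0E$. Let $M$ be a quotient in its $I_m$-adic filtration. This is a finite-dimensional $\Omega$-vector space on which $H$ acts through a finite quotient. After trivializing $P$, both $\cE_\Omega(P)$ and $\cE^\tp_\Omega(P)$ are flat over $E$. So the $I_m$-adic filtrations of $\pi_j(\cE_\Omega(P)\otimes Y)$ and $\pi_j(\cE^\tp_\Omega(P)\otimes Y)$ are finite, with quotients
\[M\ang{P}\qquad\text{and}\qquad \Omega^\tp\ang{P}\otimes_{\Omega\ang{P}}M\ang{P}.\]
The representation $M$ descends to a representation $M'$ over each sufficiently large $\Omega'$, compatibly in $\Omega'$. The two displayed modules are the unions of the $M'\ang{P}$, where $M'$ has the discrete topology in the first case and the valuation topology in the second. We must therefore show that $H^*_{\mathrm{cts}}(H;M')$ is the same for these two topologies.

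By Lazard \cite{Laz65}, the ring $\F_p[[H]]$ is noetherian. So $\F_p$ has a resolution $F_\bullet$ by finitely generated free modules. The complex $\Hom_{\F_p[[H]]}(F_\bullet,-)$ computes the continuous cohomology of discrete modules and of profinite modules. It also does so for $M'$ with the valuation topology, since $M'$ is an increasing union of compact open $H$-stable lattices and every continuous cochain takes values in one of them. This complex does not depend on the topology of $M'$.
\end{proof}

\section{Degenerations of formal groups}\label{sec:deg}

In this section we construct formal groups whose height jumps while a prescribed group of automorphisms persists.

\begin{defin}\label{def:deg}
Let $n>m\geq1$. An \emph{$H$-degeneration from height $m$ to height $n$} consists of
\begin{enumerate}
\item a complete discrete valuation ring $R$ of characteristic $p$ with finite residue field $\kappa$;
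\item an algebraic closure $\Omega$ of its fraction field;
\item a formal group $\G$ over $R$ such that $\G_\Omega$ has height $m$ and $\G_\kappa$ has height $n$;
\item a continuous injection $H\to\Aut(\G)$.
\end{enumerate}
An isomorphism of degenerations consists of compatible isomorphisms of the pairs $(R,\G)$, the fields $\Omega$, and the groups $H$.
\end{defin}

The ring $\End(\G)$ is a finite $\Z_p$-algebra that embeds in the endomorphism ring of each fiber, and it carries the $p$-adic topology. Thus $H$ acts faithfully and continuously on both fibers.

\begin{lem}\label{lem:necessary}
Let $B$ be a division algebra of dimension $d$ over $\Q_p$. Suppose that an order in $B$ acts on a formal group over a complete noetherian local $\F_p$-algebra, with special fiber of height $n$. Then the height at every prime is congruent to $n$ modulo $d$.
\end{lem}

\begin{proof}
The associated $p$-divisible group has height $n$. At a geometric point where the formal group has height $j$, its rational Tate module has dimension $n-j$ over $\Q_p$. This Tate module is a vector space over $B$.
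\end{proof}

\subsection{Cartier modules}
For an $\F_p$-algebra $A$, let $\Cart(A)$ be the $p$-typical Cartier ring. It contains $W(A)$ and elements $F,V$ with $FV=VF=p$ and $wV=V\varphi(w)$. In particular, it receives a map from the skew power series ring $W(A)[[V]]$ of sums $\sum_{i\geq0}V^iw_i$.

We use two facts from Cartier theory \cite[Ch.~IV]{Zin84}.
\begin{enumerate}
\item Formal groups over $A$ are equivalent, compatibly with base change, to $V$-adically complete left $\Cart(A)$-modules $M$ on which $V$ is injective and for which $M/VM$ is free of rank one over $A$.
\item For every $\xi\in W(A)[[V]]$, the module $\Cart(A)/\Cart(A)(F-\xi)$ is of this kind, and the class $\gamma$ of $1$ is a basis modulo $V$.
\end{enumerate}
Over a field, the height is the largest $j$ with $p\gamma\in V^jM$.

Let $k=\F_{p^m}$. The Honda formal group $\Gamma_m$ corresponds to $\xi=V^{m-1}$. Its Cartier module over $k$ is $\cO_D=W(k)[[V]]/(p-V^m)$, and its endomorphisms are the right multiplications. A unit acts on the left through right multiplication by its inverse.

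\subsection{Existence of degenerations}

\begin{prop}\label{prop:exist}
Let $H\subseteq\St_m$ be closed, and let $d$ be the dimension of its $\Q_p$-span $B\subseteq D$. Let $n=m+ld$ with $l\geq1$. There is an $H$-degeneration from height $m$ to height $n$ with $R=k[[u]]$, together with an $H$-equivariant isomorphism $\G_\Omega\cong(\Gamma_m)_\Omega$.
\end{prop}

\begin{proof}
\emph{Step 1: a presentation of $\cO_B$.} The span $B$ is a division algebra with maximal order $\cO_B=B\cap\cO_D$. Let $\F_q$ be its residue field, where $q=p^f$, and let $e$ be its ramification index over $\Q_p$. Then $d=ef$, and a uniformizer of $\cO_B$ has $V$-adic valuation $s=m/e$.

Any two lifts of $\F_q^\times$ to $\cO_D^\times$ are conjugate under the pro-$p$ group $1+V\cO_D$. After conjugating $H$, we may therefore assume that $\cO_B$ contains the standard subring $W(\F_q)\subseteq W(k)$. If $\Pi'$ is a uniformizer of $\cO_B$, then
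\[\Pi=\frac1{q-1}\sum_{\zeta\in\F_q^\times}[\zeta]\,\Pi'\,[\zeta^{-p^s}]\]
has the same leading term, and it satisfies $[\zeta]\Pi=\Pi[\zeta^{p^s}]$. By uniqueness of Teichm\"uller expansions in $\cO_D$ and in $\cO_B$, we have
\[\Pi=\sum_{j\geq0}V^{s+jf}[a_j],\qquad p=\sum_{i\geq e}\Pi^i[c_i],\]
with $a_j\in k$, $c_i\in\F_q$, and $a_0c_e\neq0$.

Let $\cP=W(\F_q)[[T]]$ be the skew power series ring with $wT=T\varphi^s(w)$, and put $\eta=\sum_{i\geq e}T^i[c_i]$. Let $J$ be the kernel of the surjection $\cP\to\cO_B$ sending $T$ to $\Pi$. Modulo the left ideal $\cP(p-\eta)$, successive approximation reduces every element of $\cP$ to one of the form $\sum T^i[b_i]$. These elements have distinct images in $\cO_B$. So the two-sided ideal $J$ equals $\cP(p-\eta)$.

\emph{Step 2: a family of formal groups.} Let $A$ be a $k$-algebra, and let
\[\pi=\sum_{j\geq0}V^{s+jf}w_j\in W(A)[[V]].\]
Since $V^f$ commutes with $W(\F_q)$, the assignment $T\mapsto\pi$ defines a ring map $\rho_\pi\colon\cP\to W(A)[[V]]$. Write $\rho_\pi(\eta)=V\xi$, and put
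\[M_\pi=\Cart(A)/\Cart(A)(F-\xi),\]
with generator $\gamma_\pi$. This is the Cartier module of a formal group over $A$.

We have $V(F-\xi)=\rho_\pi(p-\eta)$. Hence, for any Cartier module $N$ on which $V$ is injective,
\begin{equation}\label{eq:univ}
\Hom(M_\pi,N)=\{y\in N:\rho_\pi(J)y=0\}.
\end{equation}
Because $J$ is two-sided, $\rho_\pi(b)\gamma_\pi$ is killed by $\rho_\pi(J)$ for every $b\in\cP$. The rule $\gamma_\pi\mapsto\rho_\pi(b)\gamma_\pi$ therefore defines a right action of $\cO_B$ on $M_\pi$.

If $A$ is a field and $\pi$ is $V^r$ times a unit, then $p\gamma_\pi=\rho_\pi(\eta)\gamma_\pi$ shows that the height is $re$. For $\pi_0=\sum V^{s+jf}[a_j]$, formula \eqref{eq:univ} gives an $\cO_B$-equivariant map $M_{\pi_0}\to\cO_D$ with $\gamma_{\pi_0}\mapsto1$. It is an isomorphism modulo $V$, hence an isomorphism.

\emph{Step 3: the degeneration.} Let $\G$ be the formal group over $k[[u]]$ attached to
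\[\pi=V^s[u]+V^{s+lf}.\]
It carries an action of $H\subseteq\cO_B^\times$. Its special fiber has height $(s+lf)e=n$.

To identify the generic fiber, we find a unit $g=\sum_{j\geq0}V^{jf}g_j$ in $W(\Omega)[[V]]$ with $\pi g=g\pi_0$. Comparing coefficients of $V^{s+jf}$ gives equations
\[[u^{p^{jf}}]\,g_j-[a_0]\,\varphi^s(g_j)=b_j,\]
where $b_0=0$ and $b_j$ depends only on $g_0,\dots,g_{j-1}$. Since $\Omega$ is algebraically closed, each equation can be solved modulo $p$, and then in $W(\Omega)$ by successive approximation. The equation for $j=0$ has a unit solution, because $u$ and $a_0$ are nonzero.

The element $g$ commutes with $W(\F_q)$, so $\rho_\pi(b)g=g\rho_{\pi_0}(b)$ for all $b\in\cP$. By \eqref{eq:univ}, the rule $\gamma_\pi\mapsto g\gamma_{\pi_0}$ defines an $\cO_B$-equivariant map $M_\pi\to M_{\pi_0}$ over $\Omega$. It is an isomorphism because $g_0$ is a unit.
\end{proof}

\subsection{A symmetry of infinite order}
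The next result is needed only for Theorem~\ref{A}.

\begin{prop}\label{prop:symmetry}
There is an $\St_m$-degeneration from height $m$ to height $n=m^2+m$, with $\St_m=\Aut(\G_\Omega)$, that has an automorphism $\sigma$ with the following properties: $\Omega^\sigma=\F_p$, and $\sigma(x)=x^p$ for $x\in\overline\F_p$.
\end{prop}

\begin{proof}
Apply the construction above with $B=D$ and $l=1$. Then $\eta=T^m$ and $\pi=V[u]+V^{m+1}$. The resulting formal group is defined over $\F_p[[u]]$, and its special fiber is the Honda formal group $\Gamma_n$. The Frobenius $\phi$ of $k$, acting on coefficients, normalizes the action of $\cO_D$.

On the special fiber, $\cO_D$ acts through $W(k)$ and $V^{m+1}$. Right multiplication by $V^m$ is an endomorphism $\theta$ of $\Gamma_n$. It is defined over $\F_p$ and commutes with $\cO_D$. Since $\theta^{m+1}=p$, it does not lie in $\Q_p$. Put $z=\exp(p^2\theta)$.

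Let $U=k[[u_1,\dots,u_{n-1}]]$ be the Lubin--Tate ring of $(k,\Gamma_n)$ modulo $p$. Let $U'$ be its largest quotient on which $\St_m$ acts trivially. Over $U'$ every element of $\St_m$ lifts uniquely to an automorphism of the universal deformation. Since $\cO_D$ is generated by its units, the action of $\cO_D$ lifts as well. By Lemma~\ref{lem:necessary}, the height at each prime of $U'$ is congruent to $n$ modulo $m^2$, so it is $m$ or $n$. Hence $u_m$ vanishes only at the closed point of $\Spec U'$, and $\dim U'\leq1$.

Our family is classified by a map $U'\to k[[u]]$. Its kernel $\mathfrak p$ is prime and is not maximal, so it is one of the finitely many minimal primes. It is stable under $\phi$. The element $z$ acts on $U'$ because it commutes with $\St_m$. After replacing $z$ by a positive power, we may assume that it also preserves $\mathfrak p$.

Let $R\subseteq k[[u]]$ be the normalization of $U'/\mathfrak p$. It is a complete discrete valuation ring with residue field $k$, and $k((u))$ is finite over its fraction field. Let $\G$ be the pullback to $R$ of the universal deformation. This is an $\St_m$-degeneration with the same $\Omega$ and $\G_\Omega$ as before. The commuting elements $\phi$ and $z$ act on the pair $(R,\G)$ and normalize $\St_m$. Put $\sigma=\phi z$.

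We claim that $\sigma$ has infinite order on $R$. Otherwise $z^N$ acts trivially on $R$ for some $N>0$. It then lifts to an automorphism of $\G$ commuting with $\cO_D$. Since $\cO_D$ gives all endomorphisms of $\G_\Omega$, this automorphism is a scalar in $\Z_p$. Taking logarithms gives $\theta\in\Q_p$, a contradiction.

Suppose that $\sigma$ fixes an element $y\in\operatorname{Frac}(R)\setminus k$. Then it fixes a nonzero element $y'$ of the maximal ideal, namely $y^{-1}$ or $y^{p^m}-y$. The field $\operatorname{Frac}(R)$ is finite over $\F_p((y'))$, which $\sigma$ fixes pointwise. This contradicts the claim. Thus $\operatorname{Frac}(R)^\sigma=k^\sigma=\F_p$.

Finally, extend $\sigma$ to $\operatorname{Frac}(R)\otimes_k\overline\F_p$ by Frobenius on the second factor, and then to $\Omega$ in any way. The minimal polynomial over $\operatorname{Frac}(R)$ of a fixed element has fixed coefficients. So a fixed element lies in $\overline\F_p$, and hence in $\F_p$.
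\end{proof}

\section{Tate constructions and specialization}\label{sec:tate}

We now turn a degeneration into a map of spectra. Section~\ref{ss:perfect} contains the algebra, and Section~\ref{ss:special} contains the construction.

\subsection{Inverting Euler classes}\label{ss:perfect}
Let $\Gamma$ have height $n>m$ over a finite field $\kappa$, and put $E=E(\kappa,\Gamma)$ and $c=n-m$. Let $\Lambda$ be a group isomorphic to $(\Q_p/\Z_p)^c$. For $r\geq1$, let $A_r$ be the Pontryagin dual of $\Lambda[p^r]$.

The ring $E^0(BA_r)$ is finite and free over $E^0$. It classifies deformations $\G$ of $(\kappa,\Gamma)$ together with a homomorphism $\lambda\colon\Lambda[p^r]\to\G$; see \cite[\S5]{HKR00}. Here a deformation over a complete noetherian local ring includes a \emph{marking}, that is, a morphism from $(\kappa,\Gamma)$ to its special fiber.

Choose a coordinate, and let $x_a$ be the coordinate of $\lambda(a)$. This is the Euler class of the character $a$. Put
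\[\varepsilon_r=\prod_{0\neq a\in\Lambda[p^r]}x_a,\qquad
Q_r=\big(E^0(BA_r)/I_m\big)\big/(\varepsilon_r\text{-power torsion}).\]
The ring $Q_r$ is finite over $E^0$, and we give it the topology defined by the maximal ideal. Since $\varepsilon_r$ divides $\varepsilon_{r+1}$, there are transition maps $\iota\colon Q_r\to Q_{r+1}$.

\begin{lem}\label{lem:perfect}
\leavevmode
\begin{enumerate}
\item The formal group over $Q_r[\varepsilon_r^{-1}]$ has exact height $m$.
\item There is a continuous ring map $\psi\colon Q_r\to Q_{r+1}$ with $\psi(y)^{p^m}=\iota(y)$ for all $y$.
\item For every profinite set $Z$, the ring $\colim_r C(Z,Q_r)[\varepsilon_r^{-1}]$ is perfect.
\end{enumerate}
\end{lem}

\begin{proof}
Let $(\G,\lambda)$ be the universal pair over $Q_r$. Since $I_m=0$ in this ring, multiplication by $p$ factors as the $m$-fold Frobenius $\G\to\G^{(p^m)}$ followed by an isogeny $v\colon\G^{(p^m)}\to\G$ of degree $p^c$.

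Let $N\subset\G$ be the divisor of
\[\nu(x)=\prod_{a\in\Lambda[p]}(x-x_a).\]
For $a\neq b$, the difference $x_a-x_b$ is a unit multiple of $x_{a-b}$, so it is not a zero divisor. By the Vandermonde determinant, a polynomial of degree less than $p^c$ that vanishes at all these $x_a$ is zero. Apply this in each variable to the remainder of $\nu(x+_\G y)$ modulo $(\nu(x),\nu(y))$. It shows that $N$ is a subgroup of $\G$. The same argument, applied to the elements $x_a^{p^m}$, shows that the Weierstrass polynomial of $v$ is $\prod_{a\in\Lambda[p]}(x-x_a^{p^m})$. Thus
\[\ker v=N^{(p^m)}.\]
In particular, the linear coefficient of $v$ becomes a unit after inverting $\varepsilon_r$. This proves (1).

For (2), work over $Q_{r+1}$ and form the quotient formal group $\G'=\G/N$ \cite{Lub67}. Then
\[\G'^{(p^m)}=\G^{(p^m)}/\ker v\cong\G,\]
and the composite $\G\to\G'\to\G'^{(p^m)}\cong\G$ is multiplication by $p$. Define $\lambda'\colon\Lambda[p^r]\to\G'$ by letting $\lambda'(pa)$ be the image of $\lambda(a)$, for $a\in\Lambda[p^{r+1}]$. The pullback of $(\G',\lambda')$ along the $p^m$-th power map is then $(\G,\lambda|_{\Lambda[p^r]})$.

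The residue field is perfect, so $\G'$ has a unique marking that pulls back to the marking of $\G$. The marked pair $(\G',\lambda')$ is classified by a local homomorphism $\psi\colon E^0(BA_r)\to Q_{r+1}$. By construction, its $p^m$-th power is the standard map.

After inverting $\varepsilon_{r+1}$, the isogeny $\G\to\G'$ has invertible linear coefficient, so it is an isomorphism of formal groups. As $Q_{r+1}$ embeds in this localization, $\psi(I_m)=0$. Moreover, $\psi(\varepsilon_r)$ is not a zero divisor, because its $p^m$-th power is $\varepsilon_r$. Hence $\psi$ factors through $Q_r$.

For (3), apply $\psi$ pointwise. The identities $\psi(y)^{p^m}=\iota(y)=\psi(y^{p^m})$ show that the $p^m$-th power map is both surjective and injective on $\colim_rC(Z,Q_r)$. A localization of a perfect ring is perfect.
\end{proof}

\subsection{The specialization map}\label{ss:special}

\begin{thm}\label{thm:special}
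An $H$-degeneration $(R,\Omega,\G)$ with residue field $\kappa$ determines a map of $E_\infty$-rings
\[\Theta\colon E(\kappa,\G_\kappa)^{hH}\longrightarrow E(\Omega,\G_\Omega)^{hH},\]
natural in isomorphisms of degenerations. If $H$ is pro-$p$, then $\Theta$ extends to a map of $E_\infty$-rings out of $\big(E(\kappa,\G_\kappa)^{hH}\big)^{tC_p}$.
\end{thm}

\begin{proof}
Write $E=E(\kappa,\G_\kappa)$ and $\cE=\cE_\kappa$.

\emph{Step 1: an invariant point.} Let $\Lambda$ be the group of $p$-power torsion points of $\G$ with values in the maximal ideal of the valuation ring of $\Omega$. The $p$-divisible group of $\G$ has height $n$, and its connected part over $\Omega$ has height $m$. So $\Lambda\cong(\Q_p/\Z_p)^{n-m}$. The group $H$ acts continuously on $\Lambda$, and hence on each $A_r$. Let it act diagonally on $E^0(BA_r)$. This action descends to $Q_r$.

The deformation $\G$, together with the inclusion of $\Lambda[p^r]$, is classified by a continuous map from $E^0(BA_r)$ to the ring of integers of a finite extension $\Omega_r\subset\Omega$ of $\operatorname{Frac}(R)$. This map kills $I_m$ and does not kill $\varepsilon_r$. So we obtain continuous morphisms of pairs
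\begin{equation}\label{eq:point}
(Q_r,\G_E)\longrightarrow(\Omega_r,\G),
\end{equation}
compatible in $r$.

An element $h\in H$ acts on the moduli problem by changing the marking and precomposing $\lambda$. The automorphism $h$ of $\G$ is an isomorphism between our marked pair and its translate by $h$. Isomorphisms of marked deformations are unique. Therefore \eqref{eq:point} is $H$-equivariant, where $H$ acts trivially on $\Omega_r$ and in the given way on $\G$.

\emph{Step 2: an intermediate ring.} For a free $H$-set $P$, put
\[\cE_{(r)}(P)=\Tot\,\cE(P\times B_\bullet A_r).\]
Here $B_\bullet A_r$ is the nerve of $A_r$, and $H$ acts diagonally. A trivialization $P\cong H\times Z$ identifies $\cE_{(r)}(P)$ with $\cE(P)^{BA_r}$. So $\cE_{(r)}(P)$ is finite and free over $\cE(P)$, and
\[\pi_0\cE_{(r)}(P)=E^0(BA_r)\ang{P}.\]
This identification, and the corresponding one for formal groups, are natural in $P$, as one checks on orbits.

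A trivialization of $P$ also determines an element $\varepsilon_r$ of this ring. Locally on $Z$, a change of trivialization permutes the characters and changes the coordinate. It therefore multiplies $\varepsilon_r$ by a unit. Hence
\[T(P)=\colim_r\cE_{(r)}(P)[\varepsilon_r^{-1}],\qquad \cC(P)=L_{K(m)}T(P)\]
are functors from free $H$-sets to $E_\infty$-rings.

The ring $T(P)$ is flat over $\cE(P)$, so it is even periodic and $p,u_1,\dots,u_{m-1}$ is regular on it. The functor $C(Z,-)$ is exact on finitely generated $E^0$-modules. Thus
\[\pi_0T(P)/I_m=\colim_rQ_r\ang{P}[\varepsilon_r^{-1}].\]
By Lemma~\ref{lem:perfect}, this ring is perfect and its formal group has exact height $m$. By Lemma~\ref{lem:recognize}, $\cC(P)$ is its Lubin--Tate theory.

\emph{Step 3: the map.} Composition with \eqref{eq:point} gives morphisms of pairs
\[(\pi_0\cC(P)/I_m,\G_{\cC(P)})\longrightarrow(\Omega^\tp\ang{P},\G),\]
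natural in $P$. By Theorem~\ref{thm:lurie}, the full subcategory of $E_\infty$-rings spanned by the height $m$ Lubin--Tate theories is equivalent to the ordinary category of their pairs. So these morphisms lift uniquely to a natural transformation $\cC\to\cE_\Omega^\tp$. Using Lemma~\ref{lem:topology}, define $\Theta$ to be the composite
\[\Tot\,\cE(H^{\bullet+1})\longrightarrow\Tot\,\cC(H^{\bullet+1})\longrightarrow\Tot\,\cE^\tp_\Omega(H^{\bullet+1})\simeq E(\Omega,\G_\Omega)^{hH}.\]
Each step is functorial in isomorphisms of degenerations.

\emph{Step 4: the Tate construction.} If $H$ is pro-$p$, it fixes a nonzero element of the $\F_p$-vector space $\Lambda[p]$. This is an $H$-invariant surjection $A_1\to C_p$. It gives natural maps
\[\cE(P)^{BC_p}\longrightarrow\cE_{(1)}(P)\longrightarrow\cC(P)\]
that send the Euler class of a faithful character of $C_p$ to a unit. Since $\cE(P)$ is complex orientable, $\cE(P)^{tC_p}$ is the localization of $\cE(P)^{BC_p}$ at this class \cite[\S16]{GM95}. By the universal property of localization, the composite factors naturally through $\cE(P)^{tC_p}$. The required extension is
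\[(E^{hH})^{tC_p}\longrightarrow\Tot\big(\cE(H^{\bullet+1})^{tC_p}\big)\longrightarrow\Tot\,\cC(H^{\bullet+1})\longrightarrow E(\Omega,\G_\Omega)^{hH}.\qedhere\]
\end{proof}

\section{Blueshift and splitting}\label{sec:main}

We now prove the main theorems. We finish by explaining why some hypothesis on $n$ is necessary.

\subsection{Blueshift for Lubin--Tate fixed points}

\begin{thm}\label{thm:blueshift}
Let $H$, $n$, and $\G$ be as in Proposition~\ref{prop:exist}, and put $E_n=E(k,\G_k)$.
\begin{enumerate}
\item There is a map of $E_\infty$-rings $E_n^{hH}\to E(\Omega,\Gamma_m)^{hH}$. If $H$ is pro-$p$, it extends over $(E_n^{hH})^{tC_p}$.
\item If $\Sigma$ is a finite group of order divisible by $p$, there is a unit-preserving map of spectra $(E_n^{hH})^{t\Sigma}\to E_m^{hH}$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) follows from Proposition~\ref{prop:exist} and Theorem~\ref{thm:special}.

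For (2), let $H_1=H\cap(1+V\cO_D)$. This is an open normal pro-$p$ subgroup of index prime to $p$, and $\G$ is also an $H_1$-degeneration. Choose a subgroup $C_p\subseteq\Sigma$. We have unit-preserving maps
\begin{equation}\label{eq:chain}
(E_n^{hH})^{t\Sigma}\longrightarrow(E_n^{hH_1})^{tC_p}\longrightarrow E(\Omega,\Gamma_m)^{hH_1}\longrightarrow E(\Omega,\Gamma_m)^{hH}.
\end{equation}
The first is restriction, the second comes from Theorem~\ref{thm:special}, and the third is the retraction of Lemma~\ref{lem:retract}(2). Compose with the retraction of Lemma~\ref{lem:retract}(1).
\end{proof}

\subsection{Splitting for the sphere}

\begin{thm}\label{thm:split}
Let $n>m$ and $n\equiv m\bmod m^2$, and let $\Sigma$ be a finite group of order divisible by $p$. For finite $X$, the composite
\[L_{K(m)}X\longrightarrow L_{K(m)}L_{K(n)}X\longrightarrow L_{K(m)}\big((L_{K(n)}X)^{t\Sigma}\big)\]
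has a natural retraction. In particular, so does the first map.
\end{thm}

\begin{proof}
Take $H=\St_m$, so that $d=m^2$. The ring $E_n^{hH}$ is $K(n)$-local, so its unit factors through $L_{K(n)}S$. By Lemma~\ref{lem:retract}(3), the target of \eqref{eq:chain} is $L_{K(m)}S_{W(\Omega)}$. An $\F_p$-basis of $\Omega$ containing $1$ exhibits $S_{W(\Omega)}$ as a $p$-completed wedge of spheres, one of which is the unit. We obtain unit-preserving maps
\[(L_{K(n)}S)^{t\Sigma}\longrightarrow(E_n^{hH})^{t\Sigma}\longrightarrow L_{K(m)}S_{W(\Omega)}\longrightarrow L_{K(m)}S.\]
Localizing at $K(m)$ gives the retraction for $X=S$. All the functors involved are exact, so smashing with $X$ gives the general case.
\end{proof}

\subsection{Ring maps between local spheres}
The projection $S_{W(\Omega)}\to S^\wedge_p$ used above is not multiplicative. We replace it by passage to homotopy fixed points, using the following lemma.

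\begin{lem}\label{lem:difference}
Let $\Omega$ be an algebraically closed field of characteristic $p$. Let $\sigma$ be an automorphism with $\Omega^\sigma=\F_p$ that restricts to Frobenius on $\overline\F_p$. Then $\sigma$ extends to an algebraically closed field $\widetilde\Omega\supseteq\Omega$ for which the sequence
\[0\longrightarrow\F_p\longrightarrow\widetilde\Omega\xrightarrow{\ \sigma-1\ }\widetilde\Omega\longrightarrow0\]
is exact.
\end{lem}

\begin{proof}
Suppose that $a\in\Omega$ is not in the image of $\sigma-1$. Extend $\sigma$ to the rational function field $\Omega(y)$ by $\sigma(y)=y+a$. We claim that the fixed field is still $\F_p$.

If a nonconstant rational function is fixed, then so are its monic numerator and denominator in lowest terms. So some nonconstant monic polynomial is fixed. The map $x\mapsto\sigma(x)-a$ then permutes its roots, and $\sigma$ permutes the differences of its roots. These differences have finite orbits, so they are algebraic over $\Omega^\sigma=\F_p$. For any root $x$, it follows that
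\[\sigma(x)-x-a\in\overline\F_p.\]
But $\sigma-1$ is surjective on $\overline\F_p$. Hence $a$ is in the image of $\sigma-1$, a contradiction.

Extend $\sigma$ to an algebraic closure of $\Omega(y)$. The minimal polynomial of a fixed element has coefficients in $\F_p$, so the fixed field is again $\F_p$. The new field thus satisfies the hypotheses of the lemma, and $a$ now lies in the image of $\sigma-1$.

The hypotheses pass to increasing unions. By transfinite induction, there is an extension satisfying them in which every element of $\Omega$ lies in the image of $\sigma-1$. Repeat this countably many times and take the union.
\end{proof}

\begin{thm}\label{thm:ringmap}
There is a map of $E_\infty$-rings $L_{K(m^2+m)}S\to L_{K(m)}S$.
\end{thm}

\begin{proof}
Put $n=m^2+m$. Take the degeneration and the automorphism $\sigma$ of Proposition~\ref{prop:symmetry}, and the field $\widetilde\Omega$ of Lemma~\ref{lem:difference}. Theorem~\ref{thm:special} and Lemma~\ref{lem:retract}(3) give maps of $E_\infty$-rings
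\[L_{K(n)}S\longrightarrow E(k,\G_k)^{h\St_m}\xrightarrow{\ \Theta\ }L_{K(m)}S_{W(\Omega)}\longrightarrow L_{K(m)}S_{W(\widetilde\Omega)}.\]
Let $\Z$ act trivially on $L_{K(n)}S$ and through $\sigma$ on the other terms. The first map is equivariant because $L_{K(n)}S$ is the initial $K(n)$-local $E_\infty$-ring. The others are equivariant by naturality. We obtain a map of $E_\infty$-rings
\[L_{K(n)}S\longrightarrow\big(L_{K(m)}S_{W(\widetilde\Omega)}\big)^{h\Z}\simeq L_{K(m)}\big(S_{W(\widetilde\Omega)}^{h\Z}\big).\]
The equivalence holds because $(-)^{h\Z}$ is a finite limit, namely the fiber of $\sigma-1$.

The spectrum $S_{W(\widetilde\Omega)}^{h\Z}$ is $p$-complete and bounded below. Its mod $p$ homology is the homology of the complex $\sigma-1\colon\widetilde\Omega\to\widetilde\Omega$. By Lemma~\ref{lem:difference}, this is $\F_p$ in degree $0$, generated by the unit. So the unit $S^\wedge_p\to S_{W(\widetilde\Omega)}^{h\Z}$ is an equivalence, and the target above is $L_{K(m)}S$.
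\end{proof}

\subsection{An obstruction at nearby heights}

\begin{rem}\label{rem:obstruction}
Theorem~\ref{B} is false without some condition on $n$. Let $p\geq5$ and $m=p-1$, and suppose that $p\leq n<\sqrt2\,(p-1)$. By the calculation of Hopkins and Miller (see \cite{Nav10}), the class $\beta_1^{(p-1)^2}$ is nonzero in $\pi_*E_{p-1}^{hC_p}$, and hence in $\pi_*L_{K(p-1)}S$. Its Adams--Novikov filtration is at least $2(p-1)^2>n^2$. Since $p-1$ does not divide $n$, the group $\St_n$ has cohomological dimension $n^2$. So the class vanishes in $\pi_*L_{K(n)}S$, and there is no unit-preserving map $L_{K(n)}S\to L_{K(p-1)}S$.

I claim no novelty for this obstruction. I recall the case $n=p$ from the series of preprints that includes \cite{OAI26}.
\end{rem}

\end{document}
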